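\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Exp}{Exp}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\dd}{\mathfrak d}
\newcommand{\w}{\mathfrak w}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\vac}{|0\rangle}

\title{Instanton Integrals, Poisson Traces and Characteristic Polynomial\\ of the Elliptic Affine Gaudin Model}
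\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find an analogue of Talalaev's quantum characteristic polynomial for the Gaudin model of the affine algebra $\widehat{\fsl}_n$. It is an integral over ADHM data of instanton number $N$, and it continues to complex $N$. Its residue at $N=-j/n$ is a closed formula for the density of the local Hamiltonians of spin $j$. We prove that all these Hamiltonians commute, for Belavin's elliptic $r$-matrix and for trigonometric and rational $r$-matrices. The same formula gives commuting Hamiltonians of every spin for the rational model of the superalgebra $\widehat{\fsl}(n_0|n_1)$, $n_0>n_1\ge1$.
\end{abstract}

\section{Introduction}

The Hamiltonians of the $\mathfrak{gl}_n$ Gaudin model are the coefficients of one expression, the quantum characteristic polynomial $\det(\partial_z+\cL(z))$. It was found by Talalaev in the rational case~\cite{T}, and by Rubtsov, Silantyev and Talalaev in the dynamical elliptic case~\cite{RST}. If the Lie algebra is replaced by an affine one, the spin chain becomes a field theory. Feigin and Frenkel proposed these affine Gaudin models as the setting for the quantization of soliton equations and for an affine Langlands correspondence~\cite{FF2}. Their classical versions describe many integrable sigma models~\cite{V} and the elliptic field theories of~\cite{Z,LOZ}. In this paper we construct the quantum characteristic polynomial of the affine model.

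The classical local Hamiltonians are built from fractional powers of the characteristic polynomial~\cite{EHMM,LMV}. Lacroix, Vicedo and Young conjectured that they have commuting quantizations given by hypergeometric integrals over the spectral parameter~\cite{LVY1}. For the rational model with arbitrary sites, the densities were found by direct calculation in spins $1$ and $2$ for $\fsl_n$~\cite{LVY2}, and in spin $3$ for $\fsl_2$~\cite{KLT,FY}. The paper~\cite{FY} also gives the first quantum correction in all spins for $\fsl_2$. We refer to~\cite{LM} for the one-site $\fsl_2$ model up to spin $7$, to~\cite{ZB} for existence in all odd spins in a two-site $\fsl_2$ model at levels $(1,1)$, and to~\cite{FF1,Zh} for quantum KdV. We know of no earlier formula for the Gaudin densities of general spin.

Our formula is
\begin{equation}\label{intro}
 Q_N(z,p)=\int e^{\tr(p+P)([X,Z]-IJ)}\,\frac{\det\cP(z+Z)}{\cP(z)^N}\;
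 w(v_1,x)\otimes\cdots\otimes w(v_m,x)\vac .
\end{equation}
The integration is over traceless $N\times N$ matrices $Z,X,P$ and rectangular matrices $I,J$. The function $\cP$ encodes the levels at the sites $v_l$. In the rational case the loop group element is $w(u,x)=1+J(x-X)^{-1}(u-z-Z)^{-1}I$. The series $Q_N$ quantizes $\det(p+\cL(z))^{-N}$, and its coefficients are Laurent polynomials in $N$. Our main result, Theorem~\ref{main}, says that the residues $\Res_pQ_{-j/n}(z,p)$ are densities of commuting Hamiltonians.

The proof compares two factorizations of instanton spaces, one in the spectral variable and one in the space variable. Several ingredients come from earlier work. The description of instantons~\cite{ADHM} as based maps, with its factorization property, is taken from~\cite{BFG}, and the Poisson bracket on based maps from~\cite{FKMM}. The matrix $w$ has the form of Wilson's Baker function~\cite{W}. Our residue definition of the matrix integral follows~\cite{MNS}. The map comparing the two factorizations is a classical $R$-matrix in the spirit of~\cite{WX}. The idea of reaching local integrals of motion by continuation in an integer index occurs in~\cite{BLZ}.

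The plan is the following. In Subsection~\ref{s21} we continue a three-matrix integral to complex rank, and in Subsection~\ref{s22} we obtain from it Poisson traces on ADHM data. Subsections~\ref{s23} and~\ref{s24} relate these data to based maps. Subsections~\ref{s31} and~\ref{s32} define the elliptic model and its characteristic polynomial. In Subsection~\ref{s33} we study the fusion of two densities, and in Subsection~\ref{s34} we prove commutativity. Subsection~\ref{s35} treats the trigonometric, rational and super cases. In Subsection~\ref{s36} we write out the first Hamiltonians.

\section{Instanton integrals and Poisson traces}

In this section we give a meaning to the integral~\eqref{intro} and establish its invariance properties. The elliptic curve does not appear yet.

Let $\g=\fsl_n$, $n\ge2$, with the form $\tr(ab)$. For a Lie algebra $\mathfrak a$ we denote by $\Exp\mathfrak a$ its formal group. Its points are the elements of $\exp(\mathfrak a\otimes\mathfrak m)$, where $\mathfrak m$ is a nilpotent commutative algebra. A function on it is a formal series whose term of degree $d$ is a symmetric $d$-linear form on $\mathfrak a$. If $\mathfrak a$ is the vector space direct sum of subalgebras $\mathfrak b$ and $\mathfrak c$, then multiplication $\Exp\mathfrak b\times\Exp\mathfrak c\to\Exp\mathfrak a$ is bijective. All factorizations below are of this kind and are computed degree by degree.

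\subsection{A three-matrix integral in complex rank}\label{s21}

Let $Z,X,P\in\fsl_N$ and $W=\tr P[X,Z]$. We define the average with the weight $e^W$ by the rule of integration by parts:
\begin{equation}\label{SD}
 \langle1\rangle=1,\qquad \langle\operatorname{div}\xi+\xi(W)\rangle=0
 \quad\text{for all polynomial vector fields }\xi .
\end{equation}
Such an average is invariant under the group $SL_3$ acting on the triple $(Z,X,P)$. In particular, it vanishes on a monomial unless its degrees in $Z$, $X$ and $P$ are equal.

\begin{proposition}\label{matrix}
For every $N\ge1$ there is a linear functional $\langle\,\cdot\,\rangle_N$ on polynomials in $Z,X,P$ satisfying~\eqref{SD}. If $f$ is a product of traces of words, then $\langle f\rangle_N$ is determined by~\eqref{SD} and is a Laurent polynomial in $N$.
\end{proposition}

\begin{proof}
\emph{Existence.} Put $W'=W+\tr XZ=\tr X(1-\ad P)Z$. When $1-\ad P$ is invertible, let $f_P$ be the Wick average of $f$ over $X,Z$ with the weight $e^{W'}$. Write $p_{ab}=p_a-p_b$. Let $C$ be the compact cycle of unitary conjugates of traceless matrices $\operatorname{diag}(p_a)$ with $|p_{a,a+1}-1|=\varepsilon$ for $a<N$, where $\varepsilon$ is small. By Stokes' theorem, the functional
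\[
 L(f)=\int_C\det(1-\ad P)^{-1}f_P\,dP
\]
obeys integration by parts with the weight $e^{W'}$. For conjugation invariant $f$, the Weyl integration formula gives, up to a non-zero constant,
\begin{equation}\label{residue}
 L(f)=\Res_{p_{12}=1}\cdots\Res_{p_{N-1,N}=1}\;
 f_{\operatorname{diag}(p_a)}\prod_{a\ne b}\frac{p_{ab}}{1-p_{ab}} .
\end{equation}
For $f=1$ the poles are simple and the remaining factors do not vanish. Hence $L(1)\ne0$.

Grade polynomials by the weight $\deg_Z-\deg_P$. The vector field $\delta P=Z$ preserves $W'$ and has zero divergence, so $L$ kills its image. It is the raising operator of an $\fsl_2$ action, so its image contains all polynomials of positive weight. Put $\langle f\rangle_N=L(f_0)/L(1)$, where $f_0$ is the component of weight zero. If $\xi$ has weight zero, then $\xi(\tr XZ)$ has weight one, and~\eqref{SD} follows. For $\xi$ of any other weight~\eqref{SD} is trivial.

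\emph{Dependence on $N$.} Write $(Y_1,Y_2,Y_3)=(Z,X,P)$. Regard the traces of cyclic words of length at least two as free variables, and put $\tr1=N$, $\tr Y_a=0$. Apply~\eqref{SD} to the fields $\delta Y_a=f\cdot(A-N^{-1}\tr A)$, where $A$ is a word and $f$ is a product of traces. Keep the equations which involve only degrees at most $d_0$. They form a linear system over $\C[N^{\pm1}]$ with finitely many unknowns. We claim that it has at most one solution at each complex $N\ne0$.

Let $L$ be the difference of two solutions, and suppose that $d>0$ is the lowest degree in which $L\ne0$. The term $\operatorname{div}\xi$ has degree three less than $\xi(W)$. So in degree $d$ the functional $L$ kills all $f\tr(A[Y_b,Y_c])$, and the order of letters in the traces is irrelevant. For polynomials $h_i$ of $q\in\C^3$ we can therefore define
\[
 \Lambda_r(h_1,\dots,h_r)(q)=L\Big(\text{the part of degree $d$ in $Y$ of }\prod_i\tr h_i(q+Y)\Big).
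\]
This is a symmetric multidifferential operator of total order $d$ with constant coefficients.

Let $\eta=q_b^k\partial_a$ with $a\ne b$. The fields $\delta Y_a=Y_b^l-N^{-1}\tr Y_b^l$ preserve $W$ and have zero divergence. So only the scalar part of $(q_b+Y_b)^k$ contributes to $\sum_i\Lambda_r(\dots,\eta h_i,\dots)$, and it gives a total $q_a$-derivative. Hence the functional $\int\Lambda_r(h,\dots,h)\,dq$ on $C_c^\infty(\mathbb R^3)$ is invariant under $\eta$. The fields $\eta$ generate the Lie algebra of all divergence-free polynomial vector fields, because its homogeneous components are irreducible over $\fsl_3$. Thus the Euler--Lagrange expression of our functional, evaluated at $q=0$, is invariant under all divergence-free fields vanishing at $0$.

If $dh(0)\ne0$, these fields produce every variation of a finite jet of $h$ that fixes $h(0)$. To see this, take $h-h(0)$ as one of the volume-preserving coordinates. So the Euler--Lagrange expression depends only on $h(0)$. It has order $d>0$, and so it is zero. By polarization, $\int\Lambda_r(h_1,\dots,h_r)\,dq=0$ whenever $h_1$ has compact support. Adding the argument $h_{r+1}=q_a$ multiplies $\Lambda_r$ by $Nq_a$. So all moments of $\Lambda_r(h_1,\dots,h_r)$ vanish, and $\Lambda_r=0$ for all $r$. This contradiction proves the claim.

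The system thus has full column rank at every $N\ne0$, and it is consistent at all positive integers. Hence it has a unique solution over $\C(N)$, and this solution has no poles at $N\ne0$.
\end{proof}

\subsection{ADHM data and Poisson traces}\label{s22}

Now let $Z,X$ be arbitrary $N\times N$ matrices, $I$ an $N\times n$ matrix and $J$ an $n\times N$ matrix. Put
\[
 \{Z_{ab},X_{cd}\}=\delta_{ad}\delta_{bc},\qquad
 \{I_{a\alpha},J_{\beta b}\}=\delta_{ab}\delta_{\alpha\beta},\qquad \mu=[X,Z]-IJ .
\]
Then $\mu$ is the moment map of $GL_N$. A \emph{universal function} is given, for all $N$ at once, by a polynomial in $N^{\pm1}$, $\tr A$ and $(JAI)_{\alpha\beta}$, where $A$ runs over words in $Z,X$. We set $\deg Z=(1,0)$, $\deg X=(0,1)$ and $\deg I=\deg J=(\frac12,\frac12)$, and we allow formal series in this grading. We write $f\equiv h$ if the homogeneous components of $f-h$ have the form $\tr(A\mu)$. Here $A$ is a combination, with universal coefficients, of words in $Z$, $X$ and $IE_{\alpha\beta}J$. In other words, $\equiv$ permits us to replace $IJ$ by $[X,Z]$.

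For a universal function $f$, restrict $Z,X$ to traceless matrices and integrate with the weight $e^{\tr(p+P)\mu}$:
\begin{equation}\label{E}
 \mathbb E_N(f;p)=\big\langle\det(p+P)^{-n}\operatorname{Wick}(f)\big\rangle_N .
\end{equation}
The Wick contraction of $I_{a\alpha}$ with $J_{\beta b}$ is $\delta_{\alpha\beta}((p+P)^{-1})_{ab}$, and everything is expanded in $P/p$. Only components of bidegree $(d,d)$ contribute. By Proposition~\ref{matrix}, such a component contributes $p^{-nN-d}$ times a Laurent polynomial in $N$. So for an integer $j\ge1$ we can define
\[
 \mathbb T_j(f)=\Res_p\mathbb E_{-j/n}(f;p),
\]
where $\Res_p$ is the coefficient of $p^{-1}$. This functional sees only the component of bidegree $(j+1,j+1)$. Let $\partial_Z$ and $\partial_X$ be the derivatives along scalar shifts of $Z$ and $X$.

\begin{lemma}\label{trace}
If $f\equiv0$, then $\mathbb T_j(f)=0$. For all universal $f,h$ we have
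\begin{equation}\label{ptrace}
 \mathbb T_j\{f,h\}=-\frac nj\,\mathbb T_j\big(\partial_X(h\,\partial_Zf)-\partial_Z(h\,\partial_Xf)\big).
\end{equation}
\end{lemma}

\begin{proof}
We calculate at positive integers $N$ and then continue in $N$. Integration by parts in $P$ gives
$\mathbb E_N(\tr A\mu;p)=N^{-1}\partial_p\,\mathbb E_N(\tr A;p)$. At $N=-j/n$ this has no residue.

The bracket $\{f,h\}$ is the sum of $N^{-1}(\partial_Zf\,\partial_Xh-\partial_Xf\,\partial_Zh)$ and the bracket in $I$, $J$ and the traceless parts of $Z,X$. For the latter bracket the Hamiltonian field of $f$ has zero divergence. It preserves $\mu$, since $f$ is $GL_N$-invariant. So this part has zero integral, which gives~\eqref{ptrace}.
\end{proof}

\subsection{Based maps to the affine Grassmannian}\label{s23}

Fix distinct points $z_a$ of the spectral variable $u$ and distinct points $x_b$ of the space variable $x$. Put
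\[
 \dd=\bigoplus_a\g((u-z_a)),\qquad \dd_+=\bigoplus_a\g[[u-z_a]].
\]
Let $\cO$ be the ring of rational functions of $x$ vanishing at infinity, with poles only at the $x_b$. The quotient
\[
 \cZ=\Exp(\dd_+\otimes\cO)\backslash\Exp(\dd\otimes\cO)
\]
is the space of based rational maps $q(x)$ to the formal Grassmannian $\Exp\dd_+\backslash\Exp\dd$. Laurent series in two variables will always have poles of bounded order in both. For collections of such series put
\[
 (\eta,\zeta)=\sum_{a,b}\Res_{u=z_a}\Res_{x=x_b}\tr\eta\zeta .
\]
Let $\eta_-\in\dd\otimes\cO$ denote the sum of the polar parts of $\eta$ in $x$.

A \emph{gradient} of a function $F$ at the class of $\gamma$ is a collection $\eta\in\bigoplus_b\gamma^{-1}\dd_+((x-x_b))\gamma$ such that $\delta F=(\eta,\gamma^{-1}\delta\gamma)$. There is exactly one gradient in $\bigoplus_b\gamma^{-1}\dd_+[[x-x_b]]\gamma$. The others differ from it by elements of the stabilizer $\gamma^{-1}(\dd_+\otimes\cO)\gamma$. So the formula $\delta\gamma=\gamma\eta_-$ defines a vector field $\xi_F$ on $\cZ$, and we put $\{F,H\}=\xi_FH$. For functions $f,h$ on the Grassmannian this reads
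\begin{equation}\label{bracket}
 \{f(q(x)),h(q(x'))\}=\frac1{x'-x}\sum_\alpha(e_\alpha f)(q(x))\,(e^\alpha h)(q(x')),
\end{equation}
where $\sum e_\alpha\otimes e^\alpha$ is the Casimir tensor of $\dd$. As in~\cite{FKMM}, the Jacobi identity is the classical Yang--Baxter equation for the rational $r$-matrix of $\dd$.

We shall use three consequences of the definition.
\begin{itemize}\itemsep=0pt
\item[(a)] The space $\cZ$ is the Poisson product of the spaces attached to the separate $z_a$. In each factor, the maps without a pole at a given $x_b$ form a Poisson submanifold, since at such a map the gradient can be chosen regular at $x_b$.
\item[(b)] For one $z_a$ and one $x_b$, the linear part of the bracket is, up to sign, the Lie bracket of $\g[[u-z_a,x-x_b]]$.
\item[(c)] If $\varphi(u)$ is regular at the $z_a$, then the vector field
\[
 \Xi\colon\quad\delta\gamma=\varphi(u)\,\partial_x\gamma
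\]
preserves the bracket. Indeed, the substitution $x\mapsto x+\varepsilon\varphi(u)$, $\varepsilon^2=0$, preserves $\dd_+\otimes\cO$, the pairing and the operation $\eta\mapsto\eta_-$.
\end{itemize}

\subsection{The ADHM matrix}\label{s24}

Take one spectral point $z$ and one space point $x=0$. Consider the matrix
\begin{equation}\label{g}
 g(u,x)=1+J(x-X)^{-1}(u-z-Z)^{-1}I,
\end{equation}
expanded in powers of $Z$ and $X$. The exponential of the traceless part of $\log g$ is a point of $\cZ$. We denote the value of a function $F$ at this point by $F(g)$. It is a universal function.

\begin{lemma}\label{adhm}
Let $\Phi'=\varphi$. For all functions $F,H$ on $\cZ$,
\[
 \{F(g),H(g)\}\equiv\{F,H\}(g),\qquad \{F(g),\tr\Phi(z+Z)\}\equiv(\Xi F)(g).
\]
\end{lemma}

\begin{proof}
The space $\cZ$ for $\mathfrak{gl}_n$ is the Poisson product of the spaces for $\fsl_n$ and for the centre. So we may work with $\mathfrak{gl}_n$ and with $g$ itself. We take $z=0$ and use the representatives whose logarithms are polar in $u$. Then $\zeta\in\dd$ acts by $\delta g=(g\zeta g^{-1})_{\rm pol}\,g$, where the subscript denotes the polar part in $u$. Let $\Pi$ be the permutation of $\C^n\otimes\C^n$, and let $B(u)$ be its conjugate by $g(u,x)\otimes g(u,x')$. Formula~\eqref{bracket} becomes
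\begin{align}
 &(u-u')(x-x')\{g(u,x)\overset{\otimes}{,}g(u',x')\}=\big(B(u)-B(u')\big)\,g(u,x)\otimes g(u',x')\label{gg}\\
 &\quad=\Pi\big[g(u,x')\otimes g(u,x)g(u,x')^{-1}g(u',x')-g(u',x')g(u',x)^{-1}g(u,x)\otimes g(u',x)\big].\notag
\end{align}

Put $a=(x-X)^{-1}$ and $b=(u-Z)^{-1}$, and define $a',b'$ in the same way from $x',u'$. Using $b\,IJ\,b\equiv[X,b]$ and $a\,IJ\,a\equiv[a,Z]$, we obtain in turn
\begin{gather*}
 g(u,x)^{-1}\equiv1-JbaI,\qquad g(u,x)^{-1}g(u',x)\equiv1+(u-u')Jbab'I,\\
 g(u,x)g(u,x')^{-1}g(u',x')\equiv g(u',x)+(u-u')(x-x')Jaba'b'I .
\end{gather*}
Hence the bracket in~\eqref{gg} is congruent to
\[
 \Pi\big[(1+Ja'bI)\otimes Jaba'b'I-Ja'b'abI\otimes(1+Jab'I)\big].
\]
This is exactly the canonical bracket of $JabI$ with $Ja'b'I$. The two terms with the identity matrix come from $\{I,J\}$, and the other two come from $\{Z,X\}$.

The derivation $\{\,\cdot\,,\tr\Phi(Z)\}$ is $\delta X=-\varphi(Z)$. It gives $\delta g\,g^{-1}\equiv-Ja\varphi(Z)baI$. On the other hand, $\varphi(u)\,\partial_xg\,g^{-1}\equiv-\varphi(u)JabaI$. These two expressions have the same polar part in $u$, which proves the second formula.
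\end{proof}

\section{Characteristic polynomial for the affine Gaudin model}

We now let the ADHM matrix act on the sites of the model and integrate the result. We treat the elliptic case first. The proofs use only three properties of the $r$-matrix, and so they carry over to the other cases.

\subsection{Elliptic affine Gaudin model}\label{s31}

Let $\Sigma=\C/\Gamma$, where $\Gamma=\mathbb Z+\tau\mathbb Z$, and let $\theta$ be the odd theta function. Fix distinct sites $v_1,\dots,v_m\in\Sigma$, levels $k_l\in\C$ with $\sum k_l=0$, and a number $c\in\C$. Put
\[
 \cP(u)=e^{cu}\prod_l\theta(u-v_l)^{k_l},\qquad\varphi=\cP'/\cP,\qquad
 \Sigma^\circ=\Sigma\setminus\{v_1,\dots,v_m\}.
\]
The condition on the levels says that the \emph{twist function} $\varphi$ is elliptic. Let $\cR$ be the ring of elliptic functions regular on $\Sigma^\circ$.

Choose $C_1,C_2\in GL_n$ whose group commutator is a primitive $n$-th root of unity. For distinct points $z_a\in\Sigma^\circ$, let $\w$ be the Lie algebra of meromorphic $\g$-valued functions with poles only in $\bigcup(z_a+\Gamma)$ such that
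\[
 f(u+1)=C_1f(u)C_1^{-1},\qquad f(u+\tau)=C_2f(u)C_2^{-1}.
\]
These are sections of a sum of non-trivial line bundles of degree zero. Such bundles have no cohomology. Together with the residue theorem this gives, for $f,h\in\w$,
\begin{equation}\label{W}
\begin{gathered}
 \dd=\dd_+\oplus\w,\qquad \sum_a\Res_{z_a}\tr fh=0,\\
 \kappa(f,h):=\sum_lk_l\tr f(v_l)h(v_l)=-\sum_a\Res_{z_a}\varphi\tr fh .
\end{gathered}
\end{equation}
For one point $z$ and $A\in\g$, let $r_A(u-z)\in\w$ be the function with polar part $A/(u-z)$. These functions are the components of Belavin's $r$-matrix~\cite{B}.

The observables of the model form the vertex algebra $V=\bigotimes_lV^{k_l}(\g)$, the tensor product of vacuum Verma modules. We denote its fields by $Y(A,s)=\sum A_{(i)}s^{-i-1}$ and its translation operator by $T$. An element of $\w\otimes\C((x))$ acts on $V$ through its values at the sites, with the cocycle $\Res_x\kappa(\partial_xf,h)$. The $L$-operator is the matrix of currents defined by
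\[
 \tr\big(A\cL(z)\big)=-\sum_lr_A(v_l-z)^{(l)} .
\]
A \emph{local Hamiltonian} is an element of $V/TV$. It acts on modules as the integral of its field over $x$, and the commutator of the classes of $A$ and $B$ is the class of $A_{(0)}B$. It has \emph{spin} $j$ if its density has conformal weight $j+1$.

\subsection{Characteristic polynomial}\label{s32}

Consider the space $\cZ$ for one point $z\in\Sigma^\circ$ and $x=0$. By~\eqref{W}, each of its points has a unique representative $w\in\Exp(\w\otimes x^{-1}\C[x^{-1}])$. So we have a $V$-valued function on $\cZ$:
\[
 \Psi=w\vac=w(v_1,x)\otimes\cdots\otimes w(v_m,x)\vac .
\]

\begin{definition}\label{def}
Put $\omega=\det\big(\cP(z+Z)/\cP(z)\big)$, expanded in powers of $Z$. The \emph{quantum characteristic polynomial} of rank $N$ and the \emph{density of spin $j$} are
\[
 Q_N(z,p)=\mathbb E_N\big(\omega\,\Psi(g);p\big),\qquad
 S_j(z)=\Res_pQ_{-j/n}(z,p)=\mathbb T_j\big(\omega\,\Psi(g)\big),
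\]
where $g$ is the matrix~\eqref{g} and $\mathbb E_N$ is the integral~\eqref{E}.
\end{definition}

Thus $S_j(z)$ is a finite sum, whose numerical coefficients are found from~\eqref{SD} or~\eqref{residue}.

\begin{proposition}\label{symbol}
The density $S_j$ belongs to $\cR\otimes V$ and has conformal weight $j+1$. Its Poincar\'e--Birkhoff--Witt symbol of degree $j+1$ is
\[
 \Res_p\det\big(p+\cL(z)\big)^{j/n}.
\]
This polynomial in $\cL$ is non-zero exactly when $n$ does not divide $j$.
\end{proposition}

\begin{proof}
The coefficients of $\omega\Psi(g)$ are polynomials in derivatives of $\varphi(z)$ and $r_A(v_l-z)$. A shift of $z$ by a period amounts to conjugating $g$ by a constant matrix. The integral~\eqref{E} is $GL_n$-invariant, so $S_j$ is elliptic. The conformal weight is the second component of the bidegree, which is $j+1$.

Each current in $\Psi(g)$ comes with at least one pair $I,J$. So the terms with $j+1$ currents contain no $Z,X,P$, and they come from $\exp(-\tr JI\cL(z))$. The Gaussian integral of this exponential is $\det(p+\cL(z))^{-N}$.

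If $n$ divides $j$, the power $\det^{j/n}$ is a polynomial in $p$ and has no residue. Otherwise write $\det(p+\cL)=p^n+e_2p^{n-2}+\dots+e_n$. By the binomial formula, every monomial of weight $j+1$ in $e_2,\dots,e_n$ occurs in the residue with a non-zero coefficient. At least one such monomial exists.
\end{proof}

\subsection{Fusion of two densities}\label{s33}

Now take two points $z_1\ne z_2$ of $\Sigma^\circ$ and two space points $x_1=s$, $x_2=0$. The symbols $\cZ,\w,\cO$ refer to all these points, while $\cZ_a,\w_a,\cO_a$ refer to the single pair $(z_a,x_a)$. By property (a), the product $\cX=\cZ_1\times\cZ_2$ is a Poisson submanifold of $\cZ$.

Let $K_0$ be the ring of regular functions on the preimage of $\{z_1\ne z_2\}\subset\Sigma^\circ\times\Sigma^\circ$ in $(\C/n\Gamma)^2$. Functions on $\cX$ will have coefficients in $K=K_0[s^{\pm1}]$. A prime on a loop denotes $\partial_x$.

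Represent a point of $\cX$ by $h\in\Exp(\w\otimes\cO)$, and factorize $h$ at each $x_a$:
\[
 h=w_ab_a,\qquad w_a\in\Exp(\w\otimes\cO_a),\quad b_a\in\Exp(\w\otimes\C[[x-x_a]]).
\]
Near $u=z_2$ we have $h=\gamma_+\gamma_2$, where $\gamma_+$ is regular at $z_2$ and $\gamma_2$ is regular at $x_1$. So $w_1$ is the polar factor of $\gamma_+$ at $x_1$, and it is regular at $z_2$. Likewise $w_2$ is regular at $z_1$. Thus $w_a$ represents a point of $\cZ_a$, and we obtain an automorphism
\[
 R\colon\cX\to\cX,\qquad h\mapsto(w_1,w_2),
\]
whose linear part is the identity.

\begin{lemma}\label{R}
The automorphism $R$ preserves the Poisson bracket.
\end{lemma}

\begin{proof}
Let $F$ be a function on $\cZ_1$. By~\eqref{W}, the stabilizer of $w_1$ is complementary to $\w_1\otimes\cO_1$. So $F$ has a gradient $\eta$ at $w_1$ such that $\xi=\eta_-$ lies in $\w_1\otimes\cO_1$. Extend $\eta$ to the point $u=z_2$ by the Taylor series of $\xi$. Since $w_1$ and $\xi$ are regular at $z_2$, we still have $\eta\in w_1^{-1}\dd_+((x-x_1))w_1$, and $\eta-\xi$ is regular at $x_1$.

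Write $b=b_1$, and take residues in $x$ only at $x_1$. For a variation of $h$ along $\cX$,
\[
 (b^{-1}\eta b,h^{-1}\delta h)=(\eta,w_1^{-1}\delta w_1)+(\xi,\delta b\,b^{-1})=\delta(F\circ R),
\]
because $\w$ is isotropic. Hence $b^{-1}\eta b$, extended by zero at $x_2$, is a gradient of $F\circ R$ along the Poisson submanifold $\cX$. The Hamiltonian field of $F\circ R$ is therefore $\delta h=h\zeta$, where $\zeta=(b^{-1}\xi b)_-\in\w\otimes\cO_1$. Now $\zeta$ is regular at $x_2$, and $\zeta-b^{-1}\xi b$ is regular at $x_1$. Uniqueness of factorization gives
\begin{equation}\label{flow}
 \delta w_1=w_1\xi,\qquad\delta b_1=b_1\zeta-\xi b_1,\qquad
 \delta w_2=0,\qquad\delta b_2=b_2\zeta .
\end{equation}
So $R$ sends $\xi_{F\circ R}$ to $\xi_F$. The same holds for functions on $\cZ_2$.
\end{proof}

The next lemma computes the operator product. It is the place where the levels enter.

\begin{lemma}\label{ope}
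There is a scalar function $\sigma$ on $\cX$, vanishing at the origin, such that
\begin{equation}\label{fusion}
 Y(w_1\vac,s)\,w_2\vac=e^\sigma\,h\vac .
\end{equation}
Here $w_a$ is written in the coordinate $x-x_a$, and $h$ is expanded at $x=\infty$. For every function $F$ on $\cX$,
\begin{equation}\label{anomaly}
 \Xi(F\circ R)-(\Xi F)\circ R=\{F\circ R,\sigma\}.
\end{equation}
\end{lemma}

\begin{proof}
Consider a variation $\delta h=\chi h$ with $\chi\in\w\otimes\cO$, and put $\beta_a=\delta b_a\,b_a^{-1}$. Then $\delta w_a\,w_a^{-1}=\chi-w_a\beta_aw_a^{-1}$. The operator $\beta_a$ kills $\vac$. Conjugating it by $w_a$ in the central extension adds the constant $\Res_{x_a}\kappa(w_a^{-1}w_a',\beta_a)$. Hence
\[
 \delta(w_a\vac)=\big(\chi+\Res_{x_a}\kappa(w_a^{-1}w_a',\beta_a)\big)w_a\vac .
\]
The Borcherds identity says that $Y(\chi A,s)B+Y(A,s)\chi B=\chi\,Y(A,s)B$, where $\chi$ is expanded at $x_1$, $x_2$ and $\infty$ respectively. So the vector $h^{-1}Y(w_1\vac,s)w_2\vac$ varies only by a scalar factor. It equals $\vac$ at the origin. This proves~\eqref{fusion}, with
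\[
 \delta\sigma=\sum_a\Res_{x_a}\kappa(w_a^{-1}w_a',\delta b_a\,b_a^{-1}).
\]

Both sides of~\eqref{anomaly} obey the Leibniz rule in $F$. So by symmetry we may take $F$ on $\cZ_1$ and use the notation of Lemma~\ref{R}. Substitute~\eqref{flow} and the identity $b_a^{-1}w_a^{-1}w_a'b_a=h^{-1}h'-b_a^{-1}b_a'$ into $\delta\sigma$. The sum of the residues of a product of two elements of $\cO$ is zero. Therefore
\[
 \{F\circ R,\sigma\}=-\Res_{x_1}\kappa(b^{-1}b',\zeta)
 =-\Res_{x_1}\kappa(b'b^{-1},\xi)=(\xi,\varphi\,b'b^{-1}),
\]
by the last formula in~\eqref{W}. On the other hand,
\[
 \Xi(F\circ R)=(b^{-1}\eta b,\varphi\,h^{-1}h')=(\eta,\varphi\,w_1^{-1}w_1')+(\xi,\varphi\,b'b^{-1}),
\]
and the first summand is $(\Xi F)\circ R$.
\end{proof}

\begin{lemma}\label{inner}
The Casimir functions of $\cX$ are constant. There is a unique function $\rho$, vanishing to second order at the origin, such that $F\circ R=\exp(\xi_\rho)F$ for all $F$.
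\end{lemma}

\begin{proof}
Let $\mathbb D$ be the disjoint union of two formal bidiscs over $K$, each with coordinates $t,x$. Let $\mathcal B_d$ be the ring of functions of $(y_1,\dots,y_d)\in\mathbb D^d$. Functions of degree $d$ on $\cX$ are the symmetric elements of $M=\g^{\otimes d}\otimes\mathcal B_d$. By property (b), the linear part of the bracket is, up to sign, the action of $\mathfrak l=\g\otimes\mathcal B_1$ in which $A\otimes f$ acts as $\sum_if(y_i)\ad A^{(i)}$.

It suffices to show that $H^0(\mathfrak l,M)=0$ for $d\ge1$, and that every continuous $1$-cocycle is a coboundary for $d\ge2$. Indeed, the lowest non-constant term of a Casimir function is an invariant. The logarithm of $R$ is a Poisson vector field vanishing to second order, and its lowest term is such a cocycle. We subtract the corresponding Hamiltonian field and continue by induction on the degree.

Let $\ell\in\mathcal B_1$ be equal to $t$ on the first bidisc and to $t+1$ on the second. Put $\Delta_t=\prod_{i<k}(\ell(y_i)-\ell(y_k))$. Extend a cocycle, by continuity and $\mathcal B_d$-linearity, to $\g\otimes\mathcal B_{d+1}$, and invert $\Delta_t$. The ideals of the points $y_i$ become comaximal. So evaluation at these points maps our Lie algebra onto $\g^{\oplus d}\otimes\mathcal B_d[\Delta_t^{-1}]$. No single copy of $\g$ has invariants in $M[\Delta_t^{-1}]$, and this proves $H^0=0$.

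Let $\g\otimes\mathfrak j$ be the kernel of evaluation. It acts trivially, so the restriction of the cocycle to it is a homomorphism of modules which kills the commutator $\g\otimes\mathfrak j^2$. The quotient $\g\otimes\mathfrak j/\mathfrak j^2$ is a sum of $d$ modules, and on each of them only one copy of $\g$ acts. As $d\ge2$, the restriction is zero. The K\"unneth formula and $H^0(\g,\g)=0$ give $H^1(\g^{\oplus d},\g^{\otimes d})=0$. So the cocycle is the coboundary of a unique element of $M[\Delta_t^{-1}]$.

The same argument with $x$ in place of $t$ shows that this element lies in $M[\Delta_x^{-1}]$. On each component of $\mathbb D^d$, the functions $\Delta_t,\Delta_x$ are units or form a regular sequence. Hence the element lies in $M$.
\end{proof}

\subsection{Commutative families}\label{s34}

Put $D_j=\partial_z-\frac jn\varphi(z)$. A \emph{period} of spin $j$ is a linear functional on $\cR/D_j\cR$. Applying a period to $S_j$ we obtain a local Hamiltonian of spin $j$. For example, let $\gamma$ be a closed contour homologous to zero in $\Sigma^\circ$, such as a Pochhammer contour. All powers of $\cP$ are single-valued along $\gamma$, and we get the Hamiltonian
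\begin{equation}\label{H}
 H_j^\gamma=\oint_\gamma\cP(z)^{-j/n}\,\Res_pQ_{-j/n}(z,p)\,dz\ \in V/TV .
\end{equation}

\begin{theorem}\label{main}
Let $i,j\ge1$. If $\cP^{(i+j)/n}$ is not a rational function on $\Sigma$, then
\begin{equation}\label{comm}
 S_i(z_1)_{(0)}S_j(z_2)=D_iA+D_jB+TC
\end{equation}
for some $A,B,C\in\cR\otimes\cR\otimes V$, where $D_i$ acts on $z_1$ and $D_j$ on $z_2$. Hence all periods of $S_i$ commute with all periods of $S_j$. The Hamiltonians~\eqref{H} satisfy
\[
 [H_i^\gamma,H_j^{\gamma'}]=0
\]
for all values of $c$ and all levels with $\sum k_l=0$.
\end{theorem}

\begin{proof}
\emph{Step 1: horizontal functions.} We use functions on $\cX$ with values in $K$ or in $\mathcal M=(K_0\otimes V)((s))$. On the values we have the operators $\partial_{z_1}$, $\partial_{z_2}$, $\partial_{x_1}=\partial_s$ and $\partial_{x_2}=T-\partial_s$, where $T=0$ on scalars. Call a function \emph{horizontal} if its derivatives along the vector fields $\delta\gamma=-\partial_u\gamma$ and $\delta\gamma=-\partial_x\gamma$ of $\cZ_a$ are given by $\partial_{z_a}$ and $\partial_{x_a}$ respectively. This means that it does not change when we move the points of expansion $z_a,x_a$ infinitesimally and keep the loops fixed as functions of $(u,x)$.

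The definitions of the bracket, of $\Xi$ and of $R$ are unaffected by such a move. So these operations preserve horizontal functions, and $\rho$ is horizontal by its uniqueness. The function
\[
 G=Y(\Psi_1,s)\Psi_2,
\]
where $\Psi_a$ is the function $\Psi$ on $\cZ_a$, is horizontal too. For $z_a$ this is clear, and for $x_a$ it is the translation covariance of $Y$.

\emph{Step 2: the trace identity.} Take two independent sets of ADHM data. Let $g_a$ and $\omega_a$ be the corresponding matrices and weights, placed at $(z_a,x_a)$. For an $\mathcal M$-valued function $H$ put
\[
 \mathbb T(H)=(\mathbb T_i\otimes\mathbb T_j)\big(\omega_1\omega_2H(g_1,g_2)\big)
 \ \in\ \mathcal M/(D_i\mathcal M+D_j\mathcal M+\partial_s\mathcal M+T\mathcal M).
\]
On the values of horizontal functions at $(g_1,g_2)$, the derivatives $\partial_{Z_a},\partial_{X_a}$ act as $\partial_{z_a},\partial_{x_a}$. Also $\partial_Z\omega=(\partial_z+N\varphi)\omega$, and $\partial_z+N\varphi=D_j$ at $N=-j/n$.

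Let $F$ be a scalar function, and let $F$ and $H$ be horizontal. Apply~\eqref{ptrace} in each set of data to $f=F(g_1,g_2)$ and $h=\omega_1\omega_2H(g_1,g_2)$. By the previous paragraph, the right hand sides vanish in our quotient. By Lemma~\ref{adhm} with $\Phi=\log\cP$ and the first part of Lemma~\ref{trace}, the sum of the left hand sides gives
\begin{equation}\label{KMS}
 \mathbb T\big(\{F,H\}+(\Xi F)H\big)=0 .
\end{equation}

\emph{Step 3: removing the poles in $s$.} Take $F=\rho$. The operator $\xi_\rho+\Xi\rho$, whose second summand acts by multiplication, preserves horizontal functions and raises the degree. So~\eqref{KMS} shows that $\mathbb T$ is invariant, on horizontal functions, under its exponential
\[
 \exp(\xi_\rho+\Xi\rho)=e^{\tilde\sigma}\exp(\xi_\rho),\qquad
 \tilde\sigma=\int_0^1\exp(t\xi_\rho)(\Xi\rho)\,dt .
\]
By property (c) we have $[\Xi,\xi_\rho]=\xi_{\Xi\rho}$, and therefore $[\Xi,\exp(\xi_\rho)]=\xi_{\tilde\sigma}\exp(\xi_\rho)$. Comparison with~\eqref{anomaly} shows that $\sigma+\tilde\sigma$ is a Casimir function. It vanishes at the origin, so $\tilde\sigma=-\sigma$ by Lemma~\ref{inner}. Now~\eqref{fusion} gives
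\[
 \mathbb T(G)=\mathbb T(e^{-\sigma}\,G\circ R)=\mathbb T(h\vac).
\]

The left hand side is the class of $Y(S_i(z_1),s)S_j(z_2)$. The element $h$ is obtained from a point of $\cZ_1\times\cZ_2$ by a factorization in $u$ alone. So in each degree $\log h$ is a combination of products $(x-s)^{-a}x^{-b}$ with coefficients independent of $s$. The expansions of these products at $x=\infty$ contain no negative powers of $s$. Hence $h\vac$ has no pole at $s=0$.

Taking the coefficient of $s^{-1}$, we obtain~\eqref{comm} with $A,B,C\in K_0\otimes V$. Averaging over $(\Gamma/n\Gamma)^2$, we make $A,B,C$ elliptic in both variables. They may still have poles on the diagonal.

\emph{Step 4: the diagonal.} Let $U=\Sigma^\circ\times\Sigma^\circ$, and let $\Delta\subset U$ be the diagonal. The operators $D_i,D_j$ define a flat connection on $U$. The Gysin sequence for its algebraic de Rham cohomology contains the exact fragment
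\[
 H^0(\Delta)\to H^2(U)\to H^2(U\setminus\Delta).
\]
Both surfaces are affine, so $H^2$ is the space of regular functions modulo the images of $D_i$ and $D_j$. By Step 3, the class of $S_i(z_1)_{(0)}S_j(z_2)$ in $H^2(U)\otimes V/TV$ vanishes on $U\setminus\Delta$. The space $H^0(\Delta)$ is the kernel of $D_{i+j}$ on $\cR$, and it is zero by assumption. This proves~\eqref{comm}.

Finally, identify the spaces $V/TV$ at different levels by means of the negative modes. Then $[H_i^\gamma,H_j^{\gamma'}]$ is a holomorphic function of $c$ and the $k_l$. It vanishes on a dense set, so it vanishes identically.
\end{proof}

The classical model has one tower of local Hamiltonians for each zero of the twist function~\cite{LMV}. Our family has the same size.

\begin{proposition}\label{count}
Let $m\ge2$, and let $j$ be not divisible by $n$. For generic $c$ and $k_l$, the periods of $S_j$ span a subspace of dimension $m$ in $V/TV$.
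\end{proposition}

\begin{proof}
Let $\cR_d\subset\cR$ be the space of functions with poles of order at most $d$. Its dimension is $md$ for $d\ge1$. For generic levels $D_j$ is injective and raises the order of each pole by one. So $\cR/D_j\cR=\cR_{j+1}/D_j\cR_j$ has dimension $m$.

Let $E\subset\cR_{j+1}$ be spanned by the functions $\Res_p\det(p+\cL(z))^{j/n}$, where the currents take numerical values. Elements of $TV$ of weight $j+1$ have no symbol of degree $j+1$. By Proposition~\ref{symbol}, it is therefore enough to prove that $E+D_j\cR_j=\cR_{j+1}$.

This condition is Zariski open in the parameters. Replacing $\varphi$ by $\lambda\varphi$ with $\lambda\to\infty$, we reduce it to $E+\varphi\cR_j=\cR_{j+1}$. Choose $\varphi$ with $m$ simple zeros. Evaluation at these zeros identifies $\cR_{j+1}/\varphi\cR_j$ with $\C^m$. If $\cL$ vanishes at all of them, then $\cL/\varphi$ is a holomorphic section, so $\cL=0$. By a count of dimensions, the values of $\cL$ at the $m$ zeros are arbitrary. Hence $E$ maps onto $\C^m$.
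\end{proof}

\subsection{Trigonometric, rational and super cases}\label{s35}

The proof of Theorem~\ref{main} uses $\w$ and $\varphi$ only through~\eqref{W}. So Definition~\ref{def}, Proposition~\ref{symbol} and Theorem~\ref{main} hold, with the same proofs, for the following data. No averaging over $\Gamma/n\Gamma$ is needed.

In the \emph{trigonometric} case $\Sigma=\C/\mathbb Z=\C^\times$, with the coordinate $e^{2\pi iu}$. Fix a Lagrangian subalgebra of $\g\oplus\g$, for the difference of the two trace forms, which is complementary to the diagonal. The algebra $\w$ consists of the rational functions with poles only at the $z_a$ whose pair of values at $0$ and $\infty$ lies in this subalgebra. We replace $\theta(u)$ by $\sin\pi u$ and keep the condition $\sum k_l=0$.

In the \emph{rational} case $\Sigma=\C$, the functions in $\w$ are rational and vanish at infinity, and $\cP=e^{cu}\prod(u-v_l)^{k_l}$. Now the levels are arbitrary. No factorization is required: $w$ is the exponential of the traceless part of $\log g$. For $c=0$, Theorem~\ref{main} gives, for all exponents of $\widehat{\fsl}_n$, the commuting hypergeometric Hamiltonians predicted in~\cite{LVY1}.

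\begin{theorem}\label{super}
Let $\g=\fsl(n_0|n_1)$ with $n_0>n_1\ge1$, equipped with the supertrace form, and put $n=n_0-n_1$. Then Definition~\ref{def} and Theorem~\ref{main} hold for the rational model of $\widehat\g$ at arbitrary levels. The symbol of $S_j$ is $\Res_p\operatorname{Ber}(p+\cL(z))^{j/n}$, and it is non-zero for every $j\ge1$.
\end{theorem}

\begin{proof}
Let the last $n_1$ columns of $I$ and rows of $J$ be odd, and use supercommutative nilpotent algebras for the points of formal groups. The matrices $Z,X,P$ are unchanged. The Gaussian integral over $I,J$ again gives the factor $\det(p+P)^{-n}$, so Lemma~\ref{trace} holds. The calculations in Lemmas~\ref{adhm}, \ref{R} and~\ref{ope} remain valid with the supertrace and the graded permutation. They use only that the form is non-degenerate and that $\mathfrak{gl}(n_0|n_1)=\g\oplus\C$. Lemma~\ref{inner} uses only that $[\g,\g]=\g$ and that $\g$ has zero centre. All these properties hold because $n\ne0$.

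For the last assertion take $\cL=\operatorname{diag}(a,b,0,\dots|\,a+b,0,\dots)$. Then
\[
 \operatorname{Ber}(p+\cL)=p^n\Big(1+\frac{ab}{p(p+a+b)}\Big).
\]
The part of the residue that is linear in $ab$ is $\frac jn\,ab\,(-a-b)^{j-1}\ne0$.
\end{proof}

\subsection{The first Hamiltonians}\label{s36}

We illustrate the formula in the rational case. Subscripts $z$ and $x$ denote the derivatives $\partial_z$ and $T$, and products of currents mean symmetrized products of their negative modes. If $\log g=\sum M_{kl}(u-z)^{-k-1}x^{-l-1}$, then
\[
 \Psi(g)=\exp\Big(-\sum_{k,l\ge0}\frac1{k!\,l!}\tr\big(M_{kl}\,\partial_z^k\partial_x^l\cL(z)\big)\Big)\vac .
\]
Put $\nu=N^2-1$. The averages needed up to spin $3$ follow by $SL_3$-invariance from
\begin{gather*}
 \langle\tr PXZ\rangle=-\frac\nu2,\qquad
 \langle\tr P^2\tr X^2Z^2\rangle=-\frac\nu3,\qquad
 \langle\tr P^2\tr X^2\tr Z^2\rangle=-\frac{N\nu}3,\\
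 \langle\tr P^2XZXZ\rangle=\frac{N\nu}6,\qquad
 \langle\tr P^2X^2Z^2\rangle=\frac{N\nu}6-\frac\nu N .
\end{gather*}
The characteristic polynomial begins with
\[
 p^{nN}Q_N(z,p)=1+\frac N{2p^2}\tr\cL^2
 -\frac1{p^3}\Big(\frac N3\tr\cL^3+\frac{nN+2}2\tr\cL\cL_{xz}\Big)+\cdots .
\]
The quantum correction in the third term disappears precisely at $N=-2/n$. So $S_1=-\frac1{2n}\tr\cL^2$ and $S_2=\frac2{3n}\tr\cL^3$. Up to normalization, these are the densities of~\cite{LVY2}. The next coefficient gives, modulo $TV$,
\begin{align*}
 S_3={}&-\frac3{4n}\tr\cL^4+\frac9{8n^2}(\tr\cL^2)^2\\
 &+\frac{9-n^2}{n^2}\Big(\frac12\tr\cL[\cL_x,\cL_z]
 +\frac n{24}\tr\big(\cL_{xz}^2-5\cL_x\cL_{xzz}\big)+\frac{\varphi'(z)}4\tr\cL_x^2\Big).
\end{align*}
For $n=3$ this expression vanishes, and indeed $3$ is not an exponent of $\widehat{\fsl}_3$. For $n=2$ the ratio of the coefficients of $\tr\cL[\cL_x,\cL_z]$ and $(\tr\cL^2)^2$ is $20/3$, in agreement with~\cite{FY}.

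\section{Conclusion}

In Section~2 we continued the integral over ADHM data to complex instanton number. At $N=-j/n$ its residue respects the ADHM equation and kills Poisson brackets up to translations. In Section~3 we turned this Poisson trace into the density of spin $j$ of the affine Gaudin model. One formula serves for all spins, all ranks and any number of sites. The $r$-matrix enters only through the factorization that produces $w$ from $g$. The hypergeometric factor $\cP(z)^{-j/n}$ of~\cite{LVY1} is the scalar part of the weight $\det\cP(z+Z)$, and this weight cancels the central extension in the operator product.

Two questions are not settled here. First, our elliptic model is the one with Belavin's $r$-matrix. For Felder's dynamical $r$-matrix, used in~\cite{RST}, the sum $\dd_++\w$ is not direct and the dynamical parameters become fields, so the formula has to be modified. Second, we have not computed the spectrum. According to~\cite{FF2,LVY1}, the eigenvalues should be periods of affine opers. It would be interesting to derive this directly from $Q_N(z,p)$.

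\end{document}
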